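# Coleman's law for the false vacuum throughout the ordered phase of the quantum Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the false vacuum of the $d$-dimensional transverse-field Ising model, in a longitudinal field $\epsilon\to0$, survives unitary evolution for a time at least $\exp(c\epsilon^{-d})$. This is the scaling predicted by Coleman. The result holds in the thermodynamic limit, in every dimension, and for every transverse field below the critical one. The only earlier proof of this scaling required the transverse field to vanish with $\epsilon$. For $d\ge2$ we construct metastable thermal states throughout the ordered phase, with lifetime at least $\exp(c\epsilon^{1-d})$, and we prove the crossover bound $\exp[c\epsilon^{1-d}\min(\beta,\epsilon^{-1})]$ uniformly at low temperature. All of these states are in local equilibrium on volumes of order $\epsilon^{-d}$, which is optimal. The proof uses neither a perturbation series nor a spectral gap.

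## 1 Introduction

A magnet can point against a weak applied field for an enormously long time, much as a clean vapor can be compressed past its condensation point. In both cases the new phase has to begin as a bubble, and small bubbles shrink. Langer developed this picture into a theory of thermal nucleation [1]. Kobzarev, Okun and Voloshin [2] and Coleman [3] found its zero-temperature counterpart, in which the bubble appears by tunneling. The resulting *false vacuum* is now studied in cold atoms and quantum annealers [4, 5].

The standard lattice model of a false vacuum is

$$H=-J\sum_{x\sim y}Z_xZ_y-g\sum_xX_x-\epsilon\sum_xZ_x ,\qquad J,g>0, \tag{1}$$

on the $d$-dimensional cubic lattice. The couplings $J,g$ lie in the ferromagnetic phase, and $\epsilon>0$ is small. The false vacuum is the phase with negative magnetization.

### 1.1 The laws of Coleman and Langer

A bubble of radius $r$ costs surface energy of order $r^{d-1}$ and gains bulk energy of order $\epsilon r^d$. The critical radius is therefore of order $\epsilon^{-1}$, and the barrier height is of order $\epsilon^{1-d}$. In imaginary time, the barrier is occupied for a duration comparable to the critical radius or to the inverse temperature $\beta$, whichever is shorter [6]. One predicts a lifetime $\exp(c\,\Gamma)$, with

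$$\Gamma=\epsilon^{1-d}\min(\beta,\epsilon^{-1}). \tag{2}$$

This is Coleman's law $\exp(c\epsilon^{-d})$ at zero temperature, and Langer's law $\exp(c\epsilon^{1-d})$ at fixed temperature. For (1), the prediction has been examined analytically [7] and numerically [8].

The argument asks only for a surface tension, so its conclusion ought to hold however strong the quantum fluctuations are. But it does not say which state is long-lived. Nor does it explain why an imaginary-time action should control real-time evolution.

### 1.2 Rigorous theories of metastability

Penrose and Lebowitz [9] defined classical metastable states as equilibrium ensembles restricted by a constraint, and bounded the rate at which the constraint is violated. This program was carried out for the two-dimensional kinetic Ising model [10], where even the constant in the exponent is now known [11].

Much less is known for closed quantum systems.

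- Yin and Lucas [12] proved that weakly perturbed gapped ground states have a lifetime $\exp(c\epsilon^{-\alpha})$ for any $\alpha<1/(2d-1)$.
- Yin, Surace and Lucas [13] developed a general theory of metastable pure states, and obtained Coleman's exponent $d$ for perturbations of commuting Hamiltonians. Applied to (1), their theorem treats the transverse field as part of the perturbation and gives $\exp[c(J/\max(g,\epsilon))^d]$. At fixed $g$, this stays bounded as $\epsilon\to0$.
- Yin and Lucas [14] later treated a small fixed transverse field, allowing disorder, with a quantum Peierls argument. That method reaches the exponent $d-1$, and they ask whether it can be improved to $d$.

Metastable mixed states have mainly been analyzed for systems coupled to a bath [15, 16].

Both [13] and [14] start from a commuting model. The authors of [13] stress that metastability should not depend on such a starting point. They use (1), with $g$ not small, to ask what the false vacuum is and how long it lives. They also list mixed states and "metastable basins" as open directions. We address these questions for the model (1).

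### 1.3 Summary of our results

In Section 2 we define the false vacuum as the equilibrium state of $H+W$. Here $W$ is a "wall", which penalizes positive magnetization in blocks somewhat smaller than the critical bubble. This is a quantum version of the restricted ensembles of [9, 10].

Our main result is Theorem 3. When this state evolves under $H$ alone, local observables stay constant for a time $\exp(c\Gamma)$. The theorem covers the whole ordered phase, at zero and at positive temperature. Corollary 6 extends the zero-temperature bound to all states up to a constant fraction of the barrier height above the false vacuum.

The reason is that the wall is touched with probability only $e^{-c\Gamma}$, so removing it has almost no effect. Section 4 reduces this probability bound to a surface-tension estimate at $\epsilon=0$, using reflection positivity [18]. The appendices prove that estimate. They build on Lebowitz's correlation inequality [19], and on the way Lebowitz and Pfister [20] used it to prove that the classical surface tension is positive. For the classical model, surface-order estimates of this kind come from the coarse graining of Pisztora [21] and the theorem of Bodineau [22]. Severo [23] reproved the latter by sprinkling, an idea that we also use. We need estimates that are uniform in the continuous-time limit, and we derive them directly.

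## 2 Defining the false vacuum

### 2.1 Formal preliminaries: notation, order, and locality

We work on the torus $(\mathbb Z/N\mathbb Z)^d$ or on $\mathbb Z^d$. For an operator $\mathcal O$, let $|\mathcal O|$ be the number of sites in its support, and let $\mathcal O(t)=e^{iHt}\mathcal Oe^{-iHt}$. The positive constants $c,C$ may change from line to line, but never depend on $\epsilon$ or on the system size.

Set $\epsilon=0$, and restrict (1) to a cube centered at the origin, with all spins outside fixed to $Z=+1$. Consider $\langle Z_0\rangle$ in the Gibbs state, or in the ground state if $\beta=\infty$. By the Griffiths inequalities, it decreases as the cube grows. Its limit is the spontaneous magnetization $m_*(J,g,\beta)$, which increases with $J$ and decreases with $g$. Define

$$m(\beta)=\lim_{s\downarrow0}m_*(Je^{-s},ge^{s},\beta). \tag{3}$$

The model is *ordered* if $m(\beta)>0$. This is exactly the interior of the region of couplings where $m_*>0$.

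At $\beta=\infty$, being ordered means that $g/J$ is below its critical value. By monotonicity, $m(\infty)=m_*$ for all but at most countably many values of $g/J$. In $d=1$, $m(\infty)=(1-g^2/J^2)^{1/8}$ for $g<J$ [24].

We consider three regimes.

- **(Q) Quantum.** Here $d\ge1$ and $m:=m(\infty)>0$, and $\beta$ exceeds a large multiple of the block size.
- **(C) Crossover.** Here $d\ge2$ and $m:=m(\infty)>0$, and $\beta$ exceeds a large constant.
- **(T) Thermal.** Here $d\ge2$, $\beta<\infty$ is fixed, and $m:=m(\beta)>0$.

Constants may depend on $d,J,g$ and on a tolerance $\gamma\in(0,m)$. They depend on $\beta$ only in regime (T).

The only dynamical input we need is locality.

**Theorem 1** (Lieb–Robinson bound [25]). *There are $C,v$ such that, for $|\epsilon|\le1$ and on every torus,*

$$\|[\mathcal O(t),\mathcal O']\|\le C|\mathcal O|\,\|\mathcal O\|\,\|\mathcal O'\|\,e^{v|t|-\operatorname{dist}(\mathcal O,\mathcal O')},$$

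*where $\operatorname{dist}$ is the distance between the supports.*

This bound also implies that the dynamics of local operators converges in norm as $N\to\infty$.

### 2.2 The false vacuum as an equilibrium state behind a wall

Let $N$ be a multiple of $2\ell$, and tile the torus with cubic *blocks* $b$ of side $\ell$. Define the block magnetization and two projectors:

$$M_b=\ell^{-d}\sum_{x\in b}Z_x,\qquad Q_b=\mathbf 1[M_b>0],\qquad P_b=\mathbf 1[M_b>-m+\gamma].$$

Note that $Q_b\le P_b$.

**Definition 2.** *For $\kappa>0$, let*

$$W=\kappa\sum_bQ_b,\qquad \widetilde H=H+W .$$

*The false vacuum at inverse temperature $\beta$ is the Gibbs state of $\widetilde H$, or its ground state if $\beta=\infty$.*

By the Perron–Frobenius theorem the ground state is unique, so the zero-temperature false vacuum on a torus is a pure state.

We will take $\ell$ to be a small multiple of $\epsilon^{-1}$, and $\kappa$ of order $\ell^{d-1}$. The wall then outweighs the field energy $2\epsilon\ell^d$ that a block can gain by flipping. It serves only to select the initial state. All physical time evolution is generated by $H$.

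## 3 Nonperturbatively slow decay of the false vacuum

### 3.1 Lifetime and local equilibrium

**Theorem 3.** *Fix one of the three regimes, and fix $\gamma\in(0,m)$. There are $c,C,\beta_0,\epsilon_0>0$ with the following property. Let $0<\epsilon<\epsilon_0$, and suppose that $C/\epsilon\le\beta\le\infty$ in regime (Q), or $\beta_0\le\beta\le\infty$ in regime (C). Then there is a translation-invariant state $\langle\cdot\rangle$ on $\mathbb Z^d$ which satisfies the following, with $\Gamma$ given by (2).*

1. ***It is magnetized against the field:*** $\langle Z_x\rangle\le-m+\gamma$.

2. ***It is long-lived:*** *for every local operator $\mathcal O$ and every $t$,*
$$|\langle\mathcal O(t)\rangle-\langle\mathcal O\rangle|\le C|\mathcal O|^2\|\mathcal O\|\,(1+|t|)^{d+1}e^{-c\Gamma}. \tag{4}$$

3. ***It is in local equilibrium:*** *if $|\mathcal O|\le c\epsilon^{-d}$, then*
$$\langle\mathcal O^\dagger[H,\mathcal O]\rangle\ge\frac1\beta\langle\mathcal O^\dagger\mathcal O\rangle\ln\frac{\langle\mathcal O^\dagger\mathcal O\rangle}{\langle\mathcal O\mathcal O^\dagger\rangle}-\|\mathcal O\|^2e^{-c\Gamma}. \tag{5}$$
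*The first term on the right is omitted when $\beta=\infty$.*

By (4), local observables are essentially constant until the time $\exp[c\Gamma/(d+2)]$. Regimes (Q) and (T) give the laws of Coleman and Langer as lower bounds on the lifetime. Regime (C) interpolates between them.

Without its error term, and imposed for all local $\mathcal O$, (5) is the energy–entropy inequality that characterizes equilibrium states [26]. Here it is imposed only up to a finite volume, in the spirit of the local stability conditions of [13, 17]. In particular, no unitary acting on $c\epsilon^{-d}$ sites can lower the energy by more than $e^{-c\Gamma}$.

This volume is optimal up to a constant. Let $\mathcal O$ flip every spin in a cube of side $L$. Then

$$\langle\mathcal O^\dagger[H,\mathcal O]\rangle\le4dJL^{d-1}-2\epsilon(m-\gamma)L^d,$$

which violates (5) once $L$ is a large multiple of $\epsilon^{-1}$.

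### 3.2 Long lifetime from an untouched wall

For finite $\beta$, we divide imaginary time into $k$ intervals of length $T$, and define the action scale $S$:

$$k=\max(1,\lfloor\beta/\ell\rfloor),\qquad T=\beta/k,\qquad S=\ell^{d-1}T .$$

Then $\min(\beta,\ell)\le T<2\ell$.

Given an integer $R$ and constants $C_0,\beta_0$, call $(\ell,N,\beta)$ *admissible* if:

- $\ell\ge C_0$ is a multiple of $R$;
- $N\ge C_0\ell$ is a multiple of $2\ell$;
- $\beta$ is finite, with $\beta\ge C_0\ell$ in regime (Q) and $\beta\ge\beta_0$ in regime (C).

In each regime, admissibility implies $c\ell\le S\le2\ell^d$. The following estimate is proved in Section 4.

**Theorem 4.** *In each regime, and for each $\gamma\in(0,m)$, there are $a,R,C_0,\beta_0>0$ such that the following holds. If $(\ell,N,\beta)$ is admissible, $\kappa=a\ell^{d-1}$ and $0\le\epsilon\ell\le a/80$, then for every block $b$,*

$$\operatorname{Tr}\big(P_be^{-T\widetilde H}\big)^k\le p^k\operatorname{Tr}e^{-\beta\widetilde H},\qquad p=e^{-aS/20}. \tag{6}$$

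We draw two consequences. For a projector $P$ and a Hamiltonian $H'$, put $A=e^{-TH'/2}Pe^{-TH'/2}\ge0$. Hölder's inequality, applied to $\operatorname{Tr}(Ae^{-(\beta-T)H'})$, gives

$$\frac{\operatorname{Tr}(Pe^{-\beta H'})}{\operatorname{Tr}e^{-\beta H'}}\le\left[\frac{\operatorname{Tr}(Pe^{-TH'})^k}{\operatorname{Tr}e^{-\beta H'}}\right]^{1/k}. \tag{7}$$

Thus $\langle P_b\rangle\le p$ in the Gibbs state of $\widetilde H$.

Next, in regime (Q), take $\beta=k\ell$ and let $k\to\infty$ in (6). If $E_0$ is the ground-state energy of $\widetilde H$, this gives

$$\big\|e^{-\ell(\widetilde H-E_0)/2}P_b\,e^{-\ell(\widetilde H-E_0)/2}\big\|\le e^{-a\ell^d/20}. \tag{8}$$

Thus $\langle P_b\rangle\le p$ also holds in the ground state, with $S=\ell^d$.

These static bounds control the dynamics as follows.

**Proposition 5.** *Let $|\epsilon|\le1$ and $0<p<1$. Suppose that the states $\rho_s=e^{-i\widetilde Hs}\rho\,e^{i\widetilde Hs}$ satisfy $\operatorname{Tr}\rho_sQ_b\le p$ for all $s$ and $b$. Then*

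$$|\operatorname{Tr}\rho\,\mathcal O(t)-\operatorname{Tr}\rho_t\mathcal O|\le C\kappa|\mathcal O|^2\|\mathcal O\|\,|t|\,(1+|t|+\ln p^{-1})^d\sqrt p .$$

*Proof.* We have

$$\frac{d}{ds}\operatorname{Tr}\rho_s\mathcal O(t-s)=i\kappa\sum_b\operatorname{Tr}\rho_s[Q_b,\mathcal O(t-s)].$$

By Cauchy–Schwarz, each term of the sum has modulus at most $2\|\mathcal O\|\sqrt p$. At most $|\mathcal O|(2r+1)^d$ blocks lie within distance $r$ of the support of $\mathcal O$.

Use the Cauchy–Schwarz bound for blocks within distance $r_0=v|t|+\ln p^{-1}$, and Theorem 1 for the others. These two groups contribute at most $C|\mathcal O|\,\|\mathcal O\|(1+r_0)^d\sqrt p$ and $C|\mathcal O|^2\|\mathcal O\|(1+r_0)^dp$ to the sum. Now integrate over $s$ from $0$ to $t$. ∎

*Proof of Theorem 3.* Apply Theorem 4 with $\gamma/2$ in place of $\gamma$, also in the definition of $P_b$. Let $\ell$ be the largest multiple of $R$ with $\epsilon\ell\le a/80$. Then $S\ge c\Gamma$, and powers of $\ell$ and $S$ can be absorbed into $e^{-cS}$.

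Consider the false vacuum on an admissible torus. Since $\langle P_b\rangle\le p$, we have $\langle M_b\rangle\le-m+\gamma/2+2p\le-m+\gamma$. The state is stationary under $\widetilde H$, so Proposition 5 gives (4).

As an equilibrium state of $\widetilde H$, it satisfies (5) exactly with $\widetilde H$ in place of $H$ [26]. It remains to bound $\langle\mathcal O^\dagger[W,\mathcal O]\rangle$.

The operator $\mathcal O$ changes $M_b$ by at most $2|\mathcal O|\ell^{-d}$. If this is at most $m-\gamma/2$, then $Q_b\mathcal O=Q_b\mathcal OP_b$. Therefore $\langle\mathcal O^\dagger Q_b\mathcal O\rangle\le\|\mathcal O\|^2p$. Also $|\langle\mathcal O^\dagger\mathcal OQ_b\rangle|\le\|\mathcal O\|^2\sqrt p$. At most $|\mathcal O|$ blocks meet the support of $\mathcal O$, so

$$|\langle\mathcal O^\dagger[W,\mathcal O]\rangle|\le2\kappa|\mathcal O|\,\|\mathcal O\|^2\sqrt p .$$

This proves (5) on the torus.

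Finally, average the state over translations, and take a weak limit along a sequence $N\to\infty$. The bounds on $\langle M_b\rangle$ become statement 1. The bound (4) passes to the limit because the dynamics converges. The bound (5) passes to the limit because $x\ln(x/y)$ is jointly convex and lower semicontinuous. ∎

### 3.3 A metastable basin

Since (8) is a bound on an operator norm, it also applies to excited states.

**Corollary 6.** *Suppose $m=m(\infty)>0$, and choose $\ell$ and $\kappa$ as in the preceding proof. There is $c>0$ such that the following holds for small $\epsilon$, on every admissible torus. Let $\rho$ be any state supported on the spectral subspace $\widetilde H\le E_0+c\epsilon^{1-d}$. Then*

$$\operatorname{Tr}\rho\,M_b(t)\le-m+\gamma\qquad\text{for all $b$ and all }|t|\le\exp(c\epsilon^{-d}).$$

*Proof.* Let $E=a\ell^{d-1}/40$. A unit vector $\psi$ in the subspace $\widetilde H\le E_0+E$ can be written as $e^{-\ell(\widetilde H-E_0)/2}\chi$ with $\|\chi\|^2\le e^{\ell E}$. By (8), $\langle\psi|P_b|\psi\rangle\le e^{-a\ell^d/40}$.

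The subspace is invariant under $\widetilde H$, so this bound holds for every $\rho_s$. Apply Proposition 5 to $Z_x$, and average over $x\in b$. ∎

In $d\ge2$ this energy window diverges as $\epsilon\to0$, on the same scale as the nucleation barrier. Excitations within the window may be concentrated in one place, and the bound still holds.

## 4 Surface tension without perturbation theory

We use the Trotter representation. Choose a time step $\tau$ such that $T/\tau$ is a multiple of $20$. Place a classical spin $\sigma_v=\pm1$ at each vertex $v=(x,t)$, where $t\in\tau\mathbb Z/\beta\mathbb Z$. For a nearest-neighbor edge $e=vw$, write $\sigma_e=\sigma_v\sigma_w$. Let $\mu$ be the probability measure proportional to $\exp\sum_eK_e\sigma_e$, where

$$K_e=J\tau\quad\text{(spatial edges)},\qquad K_e=-\tfrac12\ln\tanh(g\tau)\quad\text{(temporal edges)}. \tag{9}$$

This represents the model at $\epsilon=0$ with no wall. Write $M_b(t)$ for the average of $\sigma$ over $b\times\{t\}$.

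A *box* is a pair $B=(b,j)$ with $0\le j<k$. There are $n=k(N/\ell)^d$ boxes, and

$$\beta N^d=\ell Sn. \tag{10}$$

Fix a Trotter time $\theta\in[T/10,9T/10)$, which we call the *offset*. Call $B$ *coherent* if $M_b(jT)$ and $M_b(jT+\theta)$ have the same sign, and both have modulus at least $m-\gamma$.

**Proposition 7.** *In each regime, and for each $\gamma\in(0,m)$, there are $a,R,C_0,\beta_0>0$ such that the following holds. For admissible $(\ell,N,\beta)$, all sufficiently small $\tau$, and every offset $\theta$,*

$$\mu(\text{at least $n/4$ boxes are incoherent})\le e^{-aSn}.$$

In words, incoherence costs a free energy per box of the order of the area of a domain wall. We sketch the proof, which is given in the appendices.

Couple the two time slices of each box, first ferromagnetically and then antiferromagnetically. The difference between the two free energies is small and monotone in the nearest-neighbor couplings. Its derivative is therefore small at some slightly weaker coupling. Lebowitz's inequality then shows that the antiferromagnetic term fails to misalign the slices. Hence most boxes contain a single large random cluster which passes through both slices. When the couplings are restored to their true values, this cluster acts as a field on the other spins and prevents them from cancelling its magnetization.

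*Proof of Theorem 4.* Let $\nu$ be the probability measure obtained by weighting $\mu$ with

$$\exp\Big(\epsilon\tau\sum_v\sigma_v-\kappa\tau\sum_{b,t}\mathbf 1[M_b(t)>0]\Big).$$

Let $\mathcal E_b$ be the event that $M_b(jT)>-m+\gamma$ for every $j$. By Trotter's formula, $\nu(\mathcal E_b)$ converges to $\operatorname{Tr}(P_be^{-T\widetilde H})^k/\operatorname{Tr}e^{-\beta\widetilde H}$ as $\tau\to0$.

Consider a spatial reflection through a plane between blocks. The weight is symmetric, and the only terms coupling the two sides are ferromagnetic edges between mirror images. Hence $\nu$ is reflection positive. The chessboard estimate [18] states that, for any set $I$ of blocks,

$$\nu\Big(\bigcap_{b\in I}\mathcal E_b\Big)\le\nu\Big(\bigcap_{\text{all }b}\mathcal E_b\Big)^{|I|(\ell/N)^d}. \tag{11}$$

We bound the numerator and the normalization of the probability on the right. By (10), the field changes each of them by a factor of at most $e^{\epsilon\ell Sn}$. We set the field aside, and note that $\kappa T=aS$.

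*Normalization.* Spin-flip symmetry gives $\mu(M_b(t)>0)\le1/2$. By Jensen's inequality, the $\mu$-expectation of the wall factor is at least $e^{-aSn/2}$.

*Numerator.* Let $n_+(\theta)$ count the boxes with $M_b(jT+\theta)>0$. Keep only the wall terms with offsets in $[T/10,9T/10)$. By convexity of the exponential, the wall factor is at most the average over $\theta$ of

$$\exp\big[-\tfrac45aS\,n_+(\theta)\big].$$

On the event $\bigcap_b\mathcal E_b$, a coherent box must have $M_b(jT)\ge m-\gamma$, and so it is counted in $n_+(\theta)$. Thus either $n_+(\theta)\ge3n/4$, or at least $n/4$ boxes are incoherent. By Proposition 7, the numerator is at most $e^{-3aSn/5}+e^{-aSn}$.

Restoring the field, and enlarging $C_0$ if necessary, we obtain

$$\nu\Big(\bigcap_b\mathcal E_b\Big)\le2\exp\big[(2\epsilon\ell-a/10)Sn\big]\le e^{-aSn/20}.$$

By (11), $\nu(\mathcal E_b)\le e^{-aSk/20}=p^k$. Letting $\tau\to0$ proves (6). ∎

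## 5 Conclusion

We have constructed the false vacuum of the quantum Ising model throughout its ordered phase. Its lifetime under unitary dynamics is bounded below by the laws of Coleman and Langer. Imaginary time enters for a concrete reason: it measures the probability of touching the wall, and that probability bounds the effect of removing the wall.

Several problems remain open. First, our lifetime bounds are one-sided. We do not prove that the infinite system eventually decays, and our constant $c$ is not the bounce action.

Second, the chessboard estimate uses the uniformity of the couplings and of the field. We do not treat the arbitrary local perturbations allowed in [13], or the disorder allowed in [14]. Proposition 5 does not rely on that structure, so these extensions need only a replacement for Theorem 4.

Finally, as in [12, 13], our initial state is adapted to the field. A sudden quench deposits a positive energy density, and its lifetime is a separate question.

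## Appendix A. Coherence in the quantum and thermal regimes

This appendix proves Proposition 7 in regimes (Q) and (T). Throughout, $\ell$ is large, and $\tau$ is small after all other parameters have been fixed. In regime (T), this means that $k=1$ and $T=\beta$.

The box $B=(b,j)$ has a *first slice* $b\times\{jT\}$ and a *second slice* $b\times\{jT+\theta\}$. Their magnetizations are denoted by $M_B$ and $M_B'$.

### A.1 Correlation inequalities

For a set $U$ of vertices, write $\sigma_U=\prod_{v\in U}\sigma_v$. A measure proportional to $\exp\sum_UK_U\sigma_U$ is *ferromagnetic* if every $K_U\ge0$. Some spins may be pinned to $+1$. The Griffiths inequalities state that, for such a measure, $\langle\sigma_U\rangle\ge0$ and $\langle\sigma_U\sigma_V\rangle\ge\langle\sigma_U\rangle\langle\sigma_V\rangle$. In particular, $\langle\sigma_U\rangle$ increases with every coupling.

**Lemma 8** (Ginibre [27], Lebowitz [19]). *Suppose that $\langle\cdot\rangle$ and $\langle\cdot\rangle'$ have couplings satisfying $|K'_U|\le K_U$ for all $U$. Then*

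$$\langle\sigma_U\sigma_V\rangle-\langle\sigma_U\sigma_V\rangle'\ge\big|\langle\sigma_U\rangle\langle\sigma_V\rangle'-\langle\sigma_V\rangle\langle\sigma_U\rangle'\big|.$$

*Proof.* Sample $\sigma$ and $\sigma'$ independently, and set $\chi_v=\sigma_v\sigma'_v$. Given $\chi$, the spins $\sigma$ have couplings $K_U+K_U'\chi_U\ge0$. Hence $\sigma_U\sigma_V(1\pm\chi_V)(1\mp\chi_U)$ has nonnegative expectation. Expanding the product gives the claim. ∎

We also use the random-cluster representation of a nearest-neighbor ferromagnet [28]. This is a law $\phi$ on configurations $\omega$ of open edges, in which all pinned vertices belong to a single cluster. It has the following standard properties.

- Giving the pinned cluster the sign $+$, and every other cluster an independent uniform sign, produces the spin measure.
- $\phi$ satisfies the FKG inequality and is stochastically increasing in the couplings.
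- Given all edges that do not touch a vertex set $D$, the remaining edges are stochastically dominated by the measure in which every vertex outside $D$ is pinned.
- Given all other edges, the edge $e$ is closed with probability at most $2e^{-2K_e}$.

### A.2 Boundary conditions and choice of scales

Define $\mu^+$ by replacing the torus with the cube $\{1,\dots,N\}^d$ and pinning its outside neighbors to $+1$. In regime (Q), also pin every spin at the time $t_0=\beta-T/20$. This time is at distance at least $T/20$ from all slices.

The change in the spatial boundary alters probabilities by a factor of at most $e^{6dJ\beta N^{d-1}}$.

To handle the pinned time, condition on all spins at temporal distance at least $1$ from $t_0$. Deleting the spatial couplings inside the remaining window changes its weights by a factor of at most $e^{CN^d}$. What is left is $N^d$ independent two-state chains with given endpoints. Each takes the value $+1$ at $t_0$ with a probability bounded below uniformly in $\tau$. So all spins at $t_0$ equal $+1$ with conditional probability at least $e^{-CN^d}$.

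By (10), any event $\mathcal E$ determined by the slices therefore satisfies

$$\mu(\mathcal E)\le\exp\big[C(\ell/N+\ell/\beta)Sn\big]\,\mu^+(\mathcal E), \tag{A1}$$

where the term $\ell/\beta$ appears only in regime (Q). It suffices to prove Proposition 7 for $\mu^+$ with $2a$ in place of $a$, and then to choose $C_0$ large.

Fix a small $\eta\in(0,m/4)$, to be chosen in terms of $m$ and $\gamma$. Constants implicit in $O(\eta)$ depend only on $m$.

Let $K_e(s)$ and $\mu_s^+$ be the couplings and measure obtained by replacing $(J,g)$ with $(Je^{-s},ge^s)$. Let $m_*(s)$ be the corresponding spontaneous magnetization, taken at zero temperature in regime (Q). By (3), we can choose $\delta\in(0,1)$ such that

$$m-\eta\le m_*(2\delta)\le m_*(\delta)\le m .$$

The number $m_*(s)$ is the decreasing limit of the magnetization at the center of a growing region with $+$ boundary conditions. The regions are space-time cubes in regime (Q), and spatial cubes times the time circle in regime (T). For each fixed region, the Trotter approximation converges as $\tau\to0$. The Griffiths inequalities therefore give the following two properties.

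**(L)** For $s\in[\delta,2\delta]$, every spin has mean at least $m_1:=m-2\eta$ under $\mu_s^+$.

**(U)** There is an integer $r$ with the following property. Call a spatial cube $\mathsf p$ of side $r$ a *patch*. Let $D(\mathsf p,t)$ consist of the vertices $(x,t')$ such that $x$ and all its spatial neighbors lie in $\mathsf p$, and $|t'-t|<r$. In regime (T), drop the restriction on $t'$. If all spins outside $D(\mathsf p,t)$ are pinned to $+1$ and $s\ge\delta$, then the mean magnetization of $\mathsf p\times\{t\}$ is at most $m+\eta$.

For (L), compare with one large region centered at the given vertex. For (U), first choose a region whose central magnetization at $s=\delta$ is close to $m_*(\delta)$. Then take $r$ so large that, for all but a small fraction of the vertices of $\mathsf p\times\{t\}$, the translate of this region centered at the vertex fits inside $D(\mathsf p,t)$.

### A.3 An antiferromagnetic coupling does not misalign the slices

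Let $\mathcal X=\sum_BM_BM_B'$.

**Lemma 9.** *There is a constant $a_1>0$ such that, with $\lambda=a_1S$, some $s\in[\delta,2\delta]$ satisfies*

$$\mu_s^+\big(e^{-\lambda\mathcal X}\big)\le e^{-\lambda n(m^2-5\eta)}.$$

The value of $s$ may depend on all the parameters. Every later estimate is uniform in $s\in[\delta,2\delta]$.

*Proof.* Let $\langle\cdot\rangle^{\rm f}$ and $\langle\cdot\rangle^{\rm a}$ denote $\mu_s^+$ weighted by $e^{\lambda\mathcal X}$ and by $e^{-\lambda\mathcal X}$, respectively. Since $\mathcal X$ is a sum of two-spin terms with positive coefficients, Lemma 8 applies to this pair. In particular,

$$\Delta_e:=\langle\sigma_e\rangle^{\rm f}-\langle\sigma_e\rangle^{\rm a}\ge0 .$$

Define

$$G(s)=\ln\frac{\mu_s^+(e^{\lambda\mathcal X})}{\mu_s^+(e^{-\lambda\mathcal X})}.$$

Then $|G|\le2\lambda n$ and $G'(s)=\sum_eK_e'(s)\Delta_e$. By the mean value theorem, some $s\in[\delta,2\delta]$ has $-G'(s)\le4\lambda n/\delta$.

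For a spatial edge, $-K_e'=Je^{-s}\tau$. For a temporal edge, $-K_e'=ge^s\tau/\sinh(2ge^s\tau)\ge1/4$. Hence, at this value of $s$,

$$\sum_{e\text{ temporal}}\Delta_e+\tau\sum_{e\text{ spatial}}\Delta_e\le C_1\lambda n, \tag{A2}$$

where $C_1$ depends only on $J$ and $\delta$.

Fix a vertex $z$. By (L) and the Griffiths inequalities, $\langle\sigma_z\sigma_v\rangle^{\rm f}\ge m_1^2$ for all $v$. Set

$$h(v)=\frac{\langle\sigma_z\sigma_v\rangle^{\rm a}}{\langle\sigma_z\sigma_v\rangle^{\rm f}} .$$

For an edge $e=vw$, apply Lemma 8 with $\sigma_U=\sigma_z\sigma_v$ and $\sigma_V=\sigma_z\sigma_w$. This gives $|h(v)-h(w)|\le\Delta_e/m_1^4$. Since $h(z)=1$, any path $\pi$ from $z$ to $w$ yields

$$\langle\sigma_z\sigma_w\rangle^{\rm a}\ge m_1^2-m_1^{-4}\sum_{e\in\pi}\Delta_e. \tag{A3}$$

In the box $(b,j)$, choose independent uniform sites $x,y\in b$, and a uniform Trotter time $t\in[jT,jT+\theta)$. Join $z=(x,jT)$ to $w=(y,jT+\theta)$ as follows. Move in time from $(x,jT)$ to $(x,t)$. Move in space to $(y,t)$, changing one coordinate after another. Then move in time to $w$.

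A given temporal edge is used with probability at most $2\ell^{-d}\le4/S$. A given spatial edge of $b$ lies on the spatial route of at most $\ell^{d+1}$ pairs $(x,y)$. So a given spatial edge of the space-time lattice is used with probability at most $\ell^{1-d}\tau/\theta\le10\tau/S$. Paths in different boxes use different edges.

Average (A3) over these choices, sum over boxes, and use (A2):

$$\langle\mathcal X\rangle^{\rm a}\ge nm_1^2-\frac{10C_1\lambda n}{m_1^4S}.$$

With $a_1=\eta m_1^4/(10C_1)$, the right side is at least $n(m^2-5\eta)$. Finally, Jensen's inequality gives

$$\frac1{\mu_s^+(e^{-\lambda\mathcal X})}=\langle e^{\lambda\mathcal X}\rangle^{\rm a}\ge e^{\lambda\langle\mathcal X\rangle^{\rm a}}. \qquad ∎$$

### A.4 Most boxes contain a dense cluster

Lemma 9 concerns weakened couplings. To return to $s=0$, we convert it into a statement about an increasing event.

Let $\phi$ be the random-cluster measure of $\mu_s^+$. Let $q_B$ be the fraction of pairs, with one vertex in each slice of $B$, that lie in the same cluster. Averaging over cluster signs gives $\mathbb E[M_BM_B'\mid\omega]=q_B$. By Jensen's inequality and Lemma 9,

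$$\phi\big(e^{-\lambda\sum_Bq_B}\big)\le e^{-\lambda n(m^2-5\eta)} .$$

Markov's inequality then gives

$$\phi\Big(\sum_Bq_B<n(m^2-6\eta)\Big)\le e^{-\eta\lambda n}. \tag{A4}$$

Tile each slice with cubes of side $R$, called *cells*, and tile each cell with patches. The multiple $R$ of $r$ and a short time $\tau_0$ are chosen below. For a slice at time $t$, we use the following terms.

- A vertex in the patch $\mathsf p$ is *far-connected* if its cluster is not contained in $D(\mathsf p,t)$.
- A cell is *crowded* if more than a fraction $m+2\eta$ of its vertices are far-connected.
- A cell is *frozen* if the temporal edge from $(x,t')$ to $(x,t'+\tau)$ is open for every site $x$ of the cell and every $t'\in[t,t+\tau_0)$.

The far-connected fraction of a patch is an increasing function of the edges touching $D(\mathsf p,t)$. These edge sets are disjoint for the patches of all first slices, and likewise for the patches of all second slices. Within either family, (U) shows that the fractions are stochastically dominated by independent variables of mean at most $m+\eta$.

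Choose $R$ so large that a cell is crowded with probability at most $\eta$, conditionally on all edges outside the edge sets of its patches. This is possible by Hoeffding's inequality.

A temporal edge is closed with conditional probability at most $2ge^2\tau$. Choose a constant $\tau_0\le\min(1,T/20)$ with $4ge^2R^d\tau_0\le\eta$. Then a cell fails to be frozen with conditional probability at most $\eta$.

Let $f_B$ be the fraction of cells that are crowded or not frozen, summed over the two slices of $B$. We have four counts to control: two types of defect, in two families of slices. Each is dominated by a binomial variable with $n(\ell/R)^d$ trials and success probability $\eta$. Hence

$$\phi\Big(\sum_Bf_B>8\eta n\Big)\le4e^{-2\eta^2n(\ell/R)^d}. \tag{A5}$$

Call $B$ *anchored* if one cluster has both of the following properties in each of the two slices of $B$:

- it contains at least a fraction $m-\gamma/4$ of the vertices;
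- all but a fraction $\gamma/4$ of the cells are frozen and meet it.

This is an increasing event.

**Lemma 10.** *For sufficiently small $\eta$, the following holds. If $\sum_Bq_B\ge n(m^2-6\eta)$ and $\sum_Bf_B\le8\eta n$, then at most $n/8$ boxes are not anchored.*

*Proof.* For a cluster $\mathcal C$, let $y_{\mathcal C}$ be the fraction of vertices in the first slice of $B$ that are far-connected and belong to $\mathcal C$. Define $y'_{\mathcal C}$ in the same way for the second slice. Then

$$\sum_{\mathcal C}y_{\mathcal C},\ \sum_{\mathcal C}y_{\mathcal C}'\ \le\ \min(1,m+2\eta+f_B). \tag{A6}$$

If two vertices are connected and one of them is not far-connected, they lie over the same spatial patch. Since $(r/\ell)^d\le\eta$ for large $\ell$,

$$q_B\le\sum_{\mathcal C}y_{\mathcal C}y_{\mathcal C}'+\eta\le m^2+5\eta+2f_B. \tag{A7}$$

Thus $\xi_B=m^2+5\eta+2f_B-q_B$ is nonnegative. The hypotheses give $\sum_B(\xi_B+f_B)\le35\eta n$. So all but at most $n/8$ boxes satisfy $\xi_B+f_B\le280\eta$.

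In such a box, both sums in (A6) are at most $m+O(\eta)$, while $\sum_{\mathcal C}y_{\mathcal C}y_{\mathcal C}'\ge m^2-O(\eta)$. Let $\mathcal C_0$ maximize $y_{\mathcal C}$. These bounds force $y_{\mathcal C_0}\ge m-O(\eta)$. The other clusters then contribute only $O(\eta)$ to $\sum y_{\mathcal C}y'_{\mathcal C}$. It follows that $y_{\mathcal C_0}'\ge m-O(\eta)$ as well.

Suppose that $\mathcal C_0$ meets a fraction $\alpha$ of the cells of one slice. Its far-connected fraction in that slice is at most $\alpha(m+2\eta)+f_B$. Hence $\alpha\ge1-O(\eta)$. All but a fraction $f_B$ of the cells are frozen. For small $\eta$, the box is therefore anchored. ∎

### A.5 Restoring the couplings

Put $L_e=K_e(0)-K_e(s)\ge0$. Take the joint law of $(\omega,\sigma)$ at parameter $s$, and weight it by $\exp\sum_eL_e\sigma_e$. Call the resulting probability measure $\mathbb P$. Its spin marginal is $\mu^+$.

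The $\omega$-marginal of $\mathbb P$ is $\phi$ weighted by

$$\mathbb E_0\Big[\exp\sum_eL_e\sigma_e\ \Big|\ \omega\Big],$$

where $\mathbb E_0$ averages over uniform signs of the unpinned clusters. The exponential is a nonnegative combination of monomials $\sigma_U$. Moreover, $\mathbb E_0[\sigma_U\mid\omega]$ is the indicator that every unpinned cluster contains an even number of vertices of $U$. This indicator is increasing in $\omega$.

By the FKG inequality, the $\omega$-marginal of $\mathbb P$ dominates $\phi$. Therefore (A4), (A5) and Lemma 10 give

$$\mathbb P(\text{more than $n/8$ boxes are not anchored})\le e^{-\eta\lambda n}+4e^{-2\eta^2n(\ell/R)^d}. \tag{A8}$$

Now condition on $\omega$. In each anchored box $B$, fix a cluster $\mathcal C_B$ as in the definition, and let $\varsigma_B$ be its sign. Call a cell of $B$ *usable* if it is frozen and meets $\mathcal C_B$.

**Lemma 11.** *There is a constant $u>0$ with the following property. Choose any set $I$ of anchored boxes, and one slice in each. Let $Y_B$ be the sum of $\varsigma_B\sigma_v$ over those vertices $v\notin\mathcal C_B$ that lie in usable cells of the chosen slice. Then*

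$$\mathbb E\Big[\exp\Big(-u\sum_{B\in I}Y_B\Big)\ \Big|\ \omega\Big]\le1 .$$

*Proof.* In a frozen cell $\mathsf c$ at time $t$, the spins are constant throughout $[t,t+\tau_0)$. Every spatial edge has $L_e\ge J(1-e^{-\delta})\tau$. We can therefore extract from $\exp\sum_eL_e\sigma_e$ a factor

$$F_{\mathsf c}(\sigma)=\exp\Big(J(1-e^{-\delta})\tau_0\sum_{e\subset\mathsf c}\sigma_e\Big)$$

for each usable cell of the chosen slices. Different cells use different edges, and the remaining factor is still ferromagnetic.

Expand $F_{\mathsf c}=\sum_{U\subset\mathsf c}\widehat F(U)\sigma_U$. The coefficient $\widehat F(U)$ vanishes when $|U|$ is odd. It is strictly positive when $|U|$ is even, because the cell is connected.

Choose $z\in\mathsf c\cap\mathcal C_B$, so that $\sigma_z=\varsigma_B$, and put $V=\mathsf c\setminus\mathcal C_B$. Inserting $e^{-uY_B}$ replaces $F_{\mathsf c}$ with

$$F_{\mathsf c,u}=F_{\mathsf c}\exp\Big(-u\,\sigma_z\sum_{v\in V}\sigma_v\Big).$$

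This function again contains only even monomials. If $V$ is empty, nothing changes. Otherwise, the derivative at $u=0$ of the coefficient of an even monomial $\sigma_U$ is

$$-\sum_{v\in V}\widehat F\big(U\,\triangle\,\{z,v\}\big)<0 .$$

A cell admits only finitely many choices of $(U,z,V)$. So there is one $u>0$, depending only on $d,R,J,\delta,\tau_0$, for which every coefficient of $F_{\mathsf c,u}$ lies between $0$ and the corresponding coefficient of $F_{\mathsf c}$.

The remaining factor has nonnegative coefficients, and $\mathbb E_0[\sigma_U\mid\omega]\ge0$ for every $U$. Replacing each $F_{\mathsf c}$ with $F_{\mathsf c,u}$ therefore cannot increase the conditional partition function. This is the claim. ∎

### A.6 Proof of Proposition 7 in regimes (Q) and (T)

If an anchored box is incoherent, then one of its slices has magnetization $M$ with $\varsigma_BM<m-\gamma$. On the other hand, the definition of an anchored box gives

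$$\varsigma_BM\ge(m-\gamma/4)-\gamma/4+\ell^{-d}Y_B .$$

Hence $Y_B<-\gamma\ell^d/2$ for that slice.

There are at most $3^n$ ways to choose a set of anchored boxes and one slice in each. By Lemma 11 and Markov's inequality,

$$\mathbb P(\text{at least $n/8$ anchored boxes are incoherent}\mid\omega)\le3^ne^{-u\gamma\ell^dn/16}.$$

Combining this with (A8), we obtain

$$\mu^+(\text{at least $n/4$ boxes are incoherent})\le e^{-\eta a_1Sn}+4e^{-2\eta^2n(\ell/R)^d}+3^ne^{-u\gamma\ell^dn/16}.$$

Since $c\ell\le S\le2\ell^d$, the right side is at most $e^{-2aSn}$ for a sufficiently small constant $a>0$ and all large $\ell$. Together with (A1), this proves the proposition. ∎

## Appendix B. The crossover regime

In regime (Q), we pinned a time slice in order to obtain property (L). The cost of doing so is what forced $\beta\ge C_0\ell$. For $d\ge2$, the pinning can be removed by the following lemma, whose proof uses only regime (Q).

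**Lemma 12.** *If $d\ge2$ and $m=m(\infty)>0$, then*

$$\liminf_{\beta\to\infty}m_*(J,g,\beta)\ge m .$$

*Proof.* Fix $\gamma\in(0,m)$, and take admissible parameters in regime (Q). Let $\mathcal E_b$ now be the event that $|M_b(jT)|<m-\gamma$ for every $j$. On $\bigcap_b\mathcal E_b$, every box is incoherent.

The chessboard estimate (11) also holds for $\mu$ and these events. Combine it with Proposition 7, let $\tau\to0$, and apply (7). In the zero-field Gibbs state on the torus, we obtain

$$\operatorname{Prob}\big(|M_b|<m-\gamma\text{ for all }b\in I\big)\le e^{-a\ell^d|I|} \tag{B1}$$

for any set $I$ of blocks. The same bound holds for every translate of the block grid. It also holds in any weak limit $N\to\infty$, which we now take.

Fix an integer $w>1/(m-\gamma)$, and let $\ell$ be a multiple of $wR$. Consider the translates of one block by the vectors in $(\ell/w)\mathbb Z^2\times\{0\}^{d-2}$. These cubes are indexed by $\mathbb Z^2$. Call a cube *clear* if its magnetization has modulus at least $m-\gamma$.

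The magnetizations of neighboring cubes differ by at most $2/w<2(m-\gamma)$. So neighboring clear cubes have magnetizations of the same sign.

Among any $j$ cubes, at least $j/w^2$ belong to a single block grid. By (B1), the probability that none of the $j$ cubes is clear is at most $e^{-a\ell^dj/w^2}$. Fix $\ell$ large. The planar Peierls argument then shows that any two given cubes are joined by a path of clear cubes with probability at least $1-\gamma$. This bound is uniform in their separation and in $\beta\ge C_0\ell$. Their magnetizations therefore satisfy

$$\langle MM'\rangle\ge(m-\gamma)^2-2\gamma .$$

On the other hand, pin the boundaries of disjoint large cubes around two distant sites $x$ and $y$. The Griffiths inequalities show that $\limsup_{|x-y|\to\infty}\langle Z_xZ_y\rangle\le m_*(J,g,\beta)^2$. Hence $m_*(J,g,\beta)^2\ge(m-\gamma)^2-2\gamma$ for all $\beta\ge C_0\ell$. Since $\gamma$ is arbitrary, the lemma follows. ∎

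*Proof of Proposition 7 in regime (C).* Follow Appendix A without pinning any time slice. The term $\ell/\beta$ is then absent from (A1).

Choose $\delta\in(0,1)$ so that the zero-temperature magnetization satisfies $m_*(3\delta)\ge m-\eta/2$. Apply Lemma 12 at the couplings $(Je^{-2\delta},ge^{2\delta})$. It provides $\beta_0$ such that the spontaneous magnetization at these couplings is at least $m-\eta$ for all $\beta\ge\beta_0$. This gives property (L).

Choose $r$ and the regions $D(\mathsf p,t)$ as in regime (Q), and increase $\beta_0$ so that $\beta_0\ge40r$. Then $T\ge\min(\beta_0,\ell)\ge40r$ for large $\ell$. The regions therefore do not wrap around the time circle, and they remain disjoint within each family of slices. Property (U) holds as before.

Appendices A.3–A.6 use the order of the model only through (L) and (U). They apply unchanged, with constants independent of $\beta\ge\beta_0$. ∎

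## References

[1] J. S. Langer, Ann. Phys. **54**, 258 (1969).

[2] I. Yu. Kobzarev, L. B. Okun and M. B. Voloshin, Sov. J. Nucl. Phys. **20**, 644 (1975).

[3] S. Coleman, Phys. Rev. D **15**, 2929 (1977).

[4] A. Zenesini et al., Nature Phys. **20**, 558 (2024).

[5] G. Humar et al., "Resonant false vacuum decay in two dimensions on a 4000-qubit quantum annealer," arXiv:2606.25889.

[6] A. D. Linde, Nucl. Phys. B **216**, 421 (1983).

[7] S. B. Rutkevich, Phys. Rev. B **60**, 14525 (1999).

[8] L. Pavešić, I. G. Moss and S. Montangero, "False vacuum decay in a two-dimensional quantum spin system," arXiv:2607.01994.

[9] O. Penrose and J. L. Lebowitz, J. Stat. Phys. **3**, 211 (1971).

[10] D. Capocaccia, M. Cassandro and E. Olivieri, Commun. Math. Phys. **39**, 185 (1974).

[11] R. H. Schonmann and S. B. Shlosman, Commun. Math. Phys. **194**, 389 (1998).

[12] C. Yin and A. Lucas, Phys. Rev. Lett. **131**, 050402 (2023).

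[13] C. Yin, F. M. Surace and A. Lucas, "Theory of metastable states in many-body quantum systems," arXiv:2408.05261.

[14] C. Yin and A. Lucas, "Robust symmetry breaking in gapless quantum magnets," arXiv:2603.13212.

[15] T. Rakovszky, B. Placke, N. P. Breuckmann and V. Khemani, "Bottlenecks in quantum channels and finite temperature phases of matter," arXiv:2412.09598.

[16] T. Bergamaschi, C.-F. Chen and U. Vazirani, "A structural theory of quantum metastability: Markov properties and area laws," arXiv:2510.08538.

[17] G. L. Sewell, Phys. Rep. **57**, 307 (1980).

[18] J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, Commun. Math. Phys. **62**, 1 (1978).

[19] J. L. Lebowitz, J. Stat. Phys. **16**, 463 (1977).

[20] J. L. Lebowitz and C.-E. Pfister, Phys. Rev. Lett. **46**, 1031 (1981).

[21] A. Pisztora, Probab. Theory Relat. Fields **104**, 427 (1996).

[22] T. Bodineau, Probab. Theory Relat. Fields **132**, 83 (2005).

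[23] F. Severo, "Slab percolation for the Ising model revisited," arXiv:2312.06831.

[24] P. Pfeuty, Ann. Phys. **57**, 79 (1970).

[25] E. H. Lieb and D. W. Robinson, Commun. Math. Phys. **28**, 251 (1972); B. Nachtergaele and R. Sims, Commun. Math. Phys. **265**, 119 (2006).

[26] O. Bratteli and D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, 2nd ed. (Springer, 1997), Section 5.3.

[27] J. Ginibre, Commun. Math. Phys. **16**, 310 (1970).

[28] G. Grimmett, *The Random-Cluster Model* (Springer, 2006), Chapters 1, 3 and 4.
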